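\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\M{\mathbb{M}}
\def\e{\varepsilon}
\def\md{\mathfrak{d}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\wh{\widehat}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Weak Universality of the KPZ Equation\\ in Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One-dimensional growth models with a general nonlinearity and space-time periodic coefficients are shown to converge to the KPZ equation at an algebraic rate, both for weak asymmetry and for weak noise. For a viscous Hamilton--Jacobi equation, the limiting coupling constant is half the second derivative of the effective Hamiltonian.
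\end{abstract}

\section{Introduction}

This paper concerns the large-scale fluctuations of an interface that grows, under random forcing, in a medium which is periodic in space and time. Our first model is
\begin{equation}\label{model}
\partial_t u=\partial_x\big(a(z)\partial_x u\big)+\sqrt\e\,F(z,\partial_x u)+\eta(z)
\quad\text{in }(\R/N\Z)\times(0,\infty),
\end{equation}
where $z=(x,t)$, $N$ is a large integer and $\e=1/N$. The coefficient $a$ is smooth, positive and $\Z^2$-periodic. The function $F(z,p)$ is periodic in $z$ and of class $C^3$, with derivatives of at most polynomial growth in $p$, and
\begin{equation}\label{F}
F(z,-p)=F(z,p),\qquad |F(z,p)|\le C(1+p^2).
\end{equation}
The noise is the Gaussian field
\begin{equation}\label{noise}
\eta(z)=\int_{\R^2}\rho(z,y)\,\xi(dy),\qquad \rho(z+n,y+n)=\rho(z,y)\quad\text{for }n\in\Z^2,
\end{equation}
where $\xi$ is a space-time white noise on $(\R/N\Z)\times\R$, extended periodically. We suppose that $\rho$ is measurable, is bounded together with each of its $z$-derivatives, and vanishes when $z-y$ is large. By the growth condition, smooth initial data give a unique global classical solution \cite[Chapters V and VI]{LSU}.

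In a homogeneous medium, models of this kind are known to rescale to the Kardar--Parisi--Zhang equation \cite{KPZ,HQ,HX}, which we write as
\begin{equation}\label{KPZ}
\partial_t h=\wh a\,\partial_x^2h+\lambda(\partial_xh)^2+v\,\partial_xh+\gamma\,\dot W,
\qquad h(\cdot,0)=h_0,
\end{equation}
with $\dot W$ a white noise on $(\R/\Z)\times\R$. By a solution we mean the Cole--Hopf solution \cite{BG}. Thus $h=(\wh a/\lambda)\log Z$, where $Z$ solves the It\^o equation
\begin{equation}\label{SHE}
\partial_tZ=\wh a\,\partial_x^2Z+v\,\partial_xZ+(\lambda\gamma/\wh a)\,Z\dot W .
\end{equation}
If $\lambda=0$, then (\ref{KPZ}) is linear and is solved directly.

Our aim is to show that this universality survives in a periodic medium and to find the coefficients of the limit. Let $Y=[0,1)^2$, let $\chi$ be the periodic solution with mean zero of $\partial_t\chi=\partial_x(a(1+\partial_x\chi))$, and let $\Gamma$ be the fundamental solution of $\partial_t-\partial_x(a\partial_x)$ in $\R^2$. Put
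\begin{equation}\label{omega}
\omega=1+\partial_x\chi,\qquad P_\infty(z)=\int_{\R^2}\partial_x\Gamma(z;z')\,\eta_\infty(z')\,dz',
\end{equation}
where $\eta_\infty$ is given by (\ref{noise}) with a white noise on the whole plane. The Gaussian field $P_\infty$ is the slope in the linear model; its variance is finite by Theorem \ref{kernel} below.

\begin{thm}\label{main1}
Let $a$, $F$ and $\eta$ be as above, and set
\begin{equation}\label{coeff}
\wh a=\fint_Ya\omega^2,\qquad
\lambda=\frac12\fint_Y\omega^2\,\E\,\partial_p^2F(z,P_\infty(z))\,dz,\qquad
\gamma^2=\fint_Y\Big(\int_{\R^2}\rho(z,y)\,dz\Big)^2dy .
\end{equation}
Let $T>0$, $h_0\in C^\infty(\R/\Z)$, and let $u$ solve (\ref{model}) with $u(x,0)=\e^{-1/2}h_0(\e x)$. There exist a number $v$, determined by $(a,F,\rho)$, and constants $C_\e$, independent of $h_0$, with the following property. For each $\e$ the function
$$
h_\e(x,t)=\sqrt\e\,u(x/\e,t/\e^2)-C_\e t
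$$
can be coupled with a solution $h$ of (\ref{KPZ}) so that
\begin{equation}\label{rate}
\lim_{\e\to0}\mathbb P\Big\{\sup_{x,\ 0\le t\le T}|h_\e(x,t)-h(x,t)|>\e^\theta\Big\}=0,
\end{equation}
where $\theta>0$ is an absolute constant. Moreover, $\e C_\e\to\fint_Y\E F(z,P_\infty(z))\,dz$.
\end{thm}

A formula for $v$ is given in Lemma \ref{drift}. This transport term can be created by the medium alone: it may be nonzero although $F$ is even and the noise is Gaussian and invariant in law under reflection (Remark \ref{example}).

In the second model the nonlinearity is of order one and the noise is weak. Consider the viscous Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_tu=a(z)\partial_x^2u+H(z,\partial_xu)+\sqrt\e\,\eta(z),
\end{equation}
where $H$ is smooth, periodic in $z$, and $|H(z,p)|\le C(1+p^2)$. No convexity or symmetry is required. A \emph{front} with slope $p$ is a smooth solution $\Phi_p$ of the equation without noise such that $\Phi_p-px-\overline H(p)t$ is periodic for some number $\overline H(p)$. In other words, the cell problem is solvable at $p$, and $\overline H$ is the effective Hamiltonian. We shall see that a front extends to a smooth family for nearby slopes. Let $m$ be the positive periodic solution of
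\begin{equation}\label{density}
\partial_tm+\partial_x^2(am)-\partial_x(bm)=0,\qquad \fint_Ym=1,\qquad\text{where } b=\partial_pH(z,\partial_x\Phi_p).
\end{equation}

\begin{thm}\label{main2}
Suppose that a front with slope $p$ exists. Let $T>0$, $h_0\in C^\infty(\R/\Z)$, and let $u$ solve (\ref{HJ}) with $u(x,0)=\Phi_p(x,0)+h_0(\e x)$ and with $u-\Phi_p$ periodic in $x$ of period $N$. Then, for suitable constants $v$ and $C_\e$ and a suitable coupling, (\ref{rate}) holds for
$$
h_\e(x,t)=(u-\Phi_p)\big(x/\e-\overline H{}'(p)\,t/\e^2,\ t/\e^2\big)-C_\e t,
$$
the other coefficients in (\ref{KPZ}) being
\begin{equation}\label{coeff2}
\lambda=\frac12\overline H{}''(p),\qquad
\wh a=\fint_Yam\,(\partial_x\partial_p\Phi_p)^2,\qquad
\gamma^2=\fint_Y\Big(\int_{\R^2}m(z)\rho(z,y)\,dz\Big)^2dy .
\end{equation}
\end{thm}

The first identity in (\ref{coeff2}) confirms, for periodic media, the prediction that the KPZ coupling is half the second derivative of the macroscopic growth velocity with respect to the tilt \cite{KS}. In particular, the limit is Gaussian at an inflection point of $\overline H$. Since all the solution maps are contractions in the uniform norm, convergence in law extends in both theorems to continuous $h_0$.

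For homogeneous media, both regimes were introduced by Hairer and Quastel \cite{HQ}, who treated even polynomials $F$ in the weakly asymmetric case. Non-polynomial nonlinearities and non-Gaussian noises were considered in \cite{HX,HShen,KWX}; see \cite{GP1,Yang} for an approach by energy solutions and \cite{AC} for lattice models with weak noise. The closest results with oscillating coefficients are due to Chen and Xu and to Hairer and Singh. Chen and Xu \cite{CX} homogenize the KPZ equation itself, with a quadratic nonlinearity and coefficients that depend on $x$ only, using a paracontrolled calculus built from the eigenfunctions of the elliptic operator. Hairer and Singh \cite{HS} allow time-dependent coefficients and apply their theory to $\Phi^4_3$ and the generalized parabolic Anderson model. These two papers regularize the noise on a separate scale, whereas our noise is correlated on the scale of the cell. We know of no earlier convergence theorem to KPZ for a non-quadratic growth law in a periodic medium, and Theorem \ref{main1} appears to be new for time-dependent media even when $F$ is quadratic. Time dependence cannot be avoided in our proof of Theorem \ref{main2}, because a static medium moves when it is observed from a frame with velocity $-\overline H{}'(p)$.

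Let us outline the proof, which uses neither regularity structures nor paracontrolled distributions. It starts from the expansion $\partial_x\Gamma\approx\omega\,\partial_x\wh\Gamma$ of Geng and Shen \cite{GS}, where $\wh\Gamma$ is the homogenized heat kernel. Expansions of this type were applied to singular equations in \cite{HS}. The remainder is almost integrable over space-time, so it behaves like a local operator. We eliminate this remainder, together with all scales below a small power of $N$, by a finite expansion in the spirit of \cite{DD,KM}. What is left is a closed equation for a slowly varying slope. Its random coefficients are compared with those of a homogeneous KPZ model by repeated use of the Gaussian Poincar\'e inequality, a technique developed for singular equations in \cite{LOTT,KWX}.

The closed equation contains a product of regularities $-1/2$ and $1/2$, which is the borderline case for Young's theory. As the noise is smooth on the scale of the cell, we may cross the borderline at the cost of an arbitrarily small power of $N$. We pay for this by adding a damping term, which suppresses the scales above a length $L$ slightly smaller than $N$. The result is a pair of approximate solutions, one for each model, that are uniformly close. The damping is then removed by the comparison principle, as in the perturbed test function method of Evans \cite{Evans}. The argument gives $\theta=10^{-6}$; we have not tried to optimize this value.

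Finally, some notation. We write $\sigma=\sqrt\e$, $|z|=|x|+|t|^{1/2}$ and $\br z=1+|z|$, so that a ball of radius $r$ has measure comparable to $r^3$. An integral operator and its kernel share the same letter. Constants $C$ may depend on the data and on $T$, but not on $N$, which is always taken to be large.

\section{Preliminaries}

To treat both theorems together we enlarge the setting. Fix $V\in\R$ and let $\Lambda=\Z(1,0)+\Z(V,1)$, a lattice with fundamental domain $Y$. In Sections 2--6 periodicity, including that in (\ref{noise}), refers to $\Lambda$. We also replace $F$ by a periodic $C^1$ function $F_\e$ of at most quadratic growth in $p$ such that
\begin{equation}\label{Fe}
|F_\e-F_0-\sigma F_1-\sigma^2F_2|(z,p)\le C\sigma^3(1+|p|)^C .
\end{equation}
Here $F_0,F_1,F_2$ are periodic $C^3$ functions, independent of $\e$, whose derivatives of order at most three have polynomial growth, and $F_0$ is even in $p$.

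\begin{thm}\label{general}
Theorem \ref{main1} holds in this setting, with $F_0$ in place of $F$ in the formulas for $\lambda$ and $\lim\e C_\e$, and with $v$ determined by $(a,F_0,F_1,\rho)$.
\end{thm}

We may assume that
\begin{equation}\label{normal}
\int_{\R^2}\rho(z,y)\,dz=\gamma\quad\text{for all }y .
\end{equation}
Indeed, the two sides are bounded functions of $y$ with the same norm in $L^2(Y)$. If they differ, let $O$ be the orthogonal reflection of $L^2(Y)$ in the hyperplane normal to their difference, and let it act separately on each cell $Y+n$, $n\in\Lambda$. Replacing $\xi$ by the white noise $O\xi$ and $\rho(z,\cdot)$ by $O\rho(z,\cdot)$ leaves $\eta$ unchanged, preserves the assumptions on $\rho$, and gives (\ref{normal}).

Let $\wh\Gamma$ be the fundamental solution of $\partial_t-\wh a\partial_x^2$. Aronson's bounds \cite{Aronson} and the interior gradient estimate give $\Gamma>0$ and, with $\tau=t-t'>0$,
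\begin{equation}\label{Gauss}
\Gamma(z;z')+\min(1,\tau)^{1/2}|\partial_x\Gamma(z;z')|\le C\tau^{-1/2}e^{-|x-x'|^2/C\tau}.
\end{equation}

\begin{thm}\label{kernel}
For every $\kappa>0$ there is $C_\kappa$ such that, for $\tau=t-t'\ge1$,
\begin{equation}\label{expansion}
|\Gamma-\wh\Gamma|(z;z')+\tau^{1/2}\big|\partial_x\Gamma-\omega(z)\partial_x\wh\Gamma\big|(z;z')
\le C_\kappa\tau^{-1+\kappa}e^{-|x-x'|^2/C_\kappa\tau}.
\end{equation}
\end{thm}

\begin{proof}
For $V=0$ this is contained in \cite[Theorems 1.1 and 1.2]{GS}. For general $V$ we apply the Bloch wave method (see \cite{JKO} for static media) to the period map. By interpolation with (\ref{Gauss}), it suffices to bound the left side by $C\tau^{-1}$ for $\tau\ge4$. We have
$$
\Gamma(z;z')=\frac1{2\pi}\int_{-\pi}^{\pi}e^{ik(x-x')}\Gamma_k(z;z')\,dk,\qquad
\Gamma_k(z;z')=\sum_{n\in\Z}\Gamma(z;x'+n,t')e^{-ik(x-x'-n)} .
$$
Let $M_k$ be the operator on $C(\R/\Z)$ with kernel $\Gamma_k(x+V,1;x',0)$. Up to translations in $x$, the operator with kernel $\Gamma_k(z;z')$ is a power of $M_k$, preceded and followed by an evolution over a time between $1$ and $2$. These two factors are bounded from $L^1$ to $C$ and from $C$ to $C^1$, respectively. All the operators are compact and analytic in $k$.

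Since $\Gamma>0$, we have $|\Gamma_k|<\Gamma_0$ and hence $\|M_k\|<1$ for $0<|k|\le\pi$. So the frequencies away from $0$ contribute $O(e^{-\tau/C})$. The operator $M_0$ is doubly stochastic with a positive kernel. For small $k$, therefore, $M_k$ has a simple leading eigenvalue $e^{-E(k)}$, and
$$
\Gamma_k(z;z')=e^{-E(k)\tau}\varphi_k(z)\varphi_k^*(z')+O(e^{-\tau/C}),
$$
an expansion that can be differentiated in $x$. Here $E(k)$ and the periodic functions $\varphi_k,\varphi^*_k$ are analytic in $k$, with $\varphi_0=\varphi_0^*=1$, $\fint_Y\varphi_k=1$, and
$$
(\partial_t-E(k))\varphi_k=(\partial_x+ik)\big(a(\partial_x+ik)\varphi_k\big).
$$
Averaging gives $E(k)=-ik\fint_Ya(\partial_x+ik)\varphi_k=O(k^2)$. The terms of first order in $k$ then give $\varphi_k=1+ik\chi+O(k^2)$. Since $\fint_Ya\omega=\fint_Ya\omega^2$ by the equation for $\chi$, we obtain
$$
(\partial_x+ik)\varphi_k=ik\omega+O(k^2),\qquad E(k)=\wh ak^2+O(|k|^3).
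$$
Thus the errors in $\Gamma$ and $\partial_x\Gamma$ are at most $C\int|k|^j(|k|+|k|^3\tau)e^{-\wh ak^2\tau/2}dk+Ce^{-\tau/C}$, with $j=0$ and $j=1$ respectively. These are $O(\tau^{-1})$ and $O(\tau^{-3/2})$.
\end{proof}

It is convenient to make time periodic. Fix an integer $T_0\ge T+2$ and put
$$
\T_N=\R^2/\Lambda_N,\qquad \Lambda_N=\Z(N,0)+\Z\,T_0N^2(V,1).
$$
We identify $\T_N$ with $(\R/N\Z)\times[-N^2,(T_0-1)N^2)$, use the induced distance, and regard $\xi$ as a white noise on $\T_N$. This does not alter $\eta$ for $0\le t\le TN^2$. The following parameters are fixed from now on:
\begin{equation}\label{param}
\delta=10^{-5},\quad \mu=N^{-\delta},\quad L=\mu N,\quad \beta=\tfrac12+\tfrac{\delta}{10},\quad
\ell\in2^{\Z}\cap\big(\tfrac12N^{1/100},N^{1/100}\big].
\end{equation}

For a family of random variables and positive numbers $K$, we write $\mathcal X\prec K$ if $\|\mathcal X\|_{L^q(\mathbb P)}\le C_{q,\kappa}N^\kappa K$ for all $q<\infty$ and $\kappa>0$, uniformly in $N$ and in any points and scales involved. Such bounds can be multiplied and integrated, and they absorb powers of $\log N$. Every field for which we need a uniform bound has a H\"older norm $\prec N^C$, by Kolmogorov's criterion and local parabolic regularity. Using a grid with polynomially many points, we may therefore pass from pointwise bounds to uniform ones, and we do so without comment.

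On $\T_N$ define
$$
G=\big(\partial_t-\partial_x(a\partial_x)+L^{-2}\big)^{-1},\qquad D=\partial_xG,
$$
and let $\wh G$, $\wh D$ be the same operators for the constant $\wh a$. The kernel of $G$ is the periodization of $e^{-(t-t')/L^2}\Gamma$. On functions of $t$ alone, $D=\wh D=0$ and $G=\wh G$.

A \emph{scale} is a power of $2$ in $[1/8,N]$. A \emph{bump} at scale $r$ is a function with
$$
|\partial_x^i\partial_t^j\varphi(z)|\le C_{ijn}\,r^{-3-i-2j}(1+|z-z_0|/r)^{-n}\qquad\text{for all }i,j,n
$$
and some $z_0$. Let $\zeta(k,\tau)$ be smooth and even in each variable, with $\zeta=1$ if $|k|+|\tau|^{1/2}\le1$ and $\zeta=0$ if $|k|+|\tau|^{1/2}\ge2$. Let $S_r$ be the Fourier multiplier $\zeta(rk,r^2\tau)$. For $r\ge1$ it maps a periodic function to its mean, and $\wh DS_r=0$ for $r\ge N$. For scales $r,R\ge1$ put
$$
\wh D_r=\wh D(S_r-S_{2r}),\qquad D^R=D-\omega\wh DS_R,\qquad\text{so that}\quad D=D^R+\omega\sum_{R\le r\le N}\wh D_r .
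$$
The kernels of $S_r$ and $r^{-1}\wh D_r$ are bumps at scale $r$. From $D^R=(D-\omega\wh D)+\omega\wh D(1-S_R)$, (\ref{Gauss}) and Theorem \ref{kernel} we get
\begin{equation}\label{DR}
D^R(z,z')\prec\frac{R}{|z-z'|^2\br{z-z'}},\qquad (G-\wh G)(z,z')\prec\frac1{|z-z'|^2}.
\end{equation}
In particular,
\begin{equation}\label{conv}
\int|D^R(z,z')|\,\br{z'-y}^{-\alpha}dz'\prec R\,\br{z-y}^{-\alpha}\qquad\text{for }0\le\alpha\le3 .
\end{equation}

Let $\|U\|_\alpha$ be the parabolic Besov $B^\alpha_{\infty,\infty}$ norm of $U(Lx,L^2t)$. It is equivalent to $\sup_{r\le L}(L/r)^\alpha\|S_rU\|_\infty$ if $\alpha<0$, and to $\|U\|_\infty+L^\alpha[U]_{C^\alpha}$ if $0<\alpha<1$. The operators $S_r$ are uniformly bounded in these norms. We shall use the Schauder estimates for constant coefficients and Young's product estimate \cite[Proposition 4.14]{Hairer}, which applies because $\beta>1/2$:
\begin{equation}\label{Young}
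\|\wh DU\|_{\alpha+1}\le CL\|U\|_\alpha,\qquad \|\wh GU\|_{\alpha+2}\le CL^2\|U\|_\alpha,\qquad
\|U\phi\|_{\beta-1}\le C\|U\|_{\beta-1}\|\phi\|_\beta .
\end{equation}

\section{An expansion of the nonlinearity}

Let $X=G\eta$ and $P=\partial_xX$. With primes denoting derivatives in $p$, set
$$
f=F_0(z,P),\quad f_j=F_j(z,P),\quad A=F_0'(z,P),\quad A_1=F_1'(z,P),\quad B=\tfrac12F_0''(z,P).
$$
Since $F_0$ is even and $P$ is a centered Gaussian field, $\E A=0$. For $|\sigma q|\le1$, (\ref{Fe}) gives
\begin{equation}\label{Taylor}
\begin{aligned}
F_\e(z,P+\sigma q)={}&f+\sigma(f_1+Aq)+\sigma^2(f_2+A_1q+Bq^2)\\
&+O\big(\sigma^3(1+|q|)^3(1+|P|)^C\big).
\end{aligned}
\end{equation}
Put $Q=Df$ and $g=f_1+AQ$. Our approximate solutions will have slope $P+\sigma q$, with $q$ close to
\begin{equation}\label{ansatz}
Q+\omega\phi+\sigma\big\{D^\ell g+\phi\,D^\ell(A\omega)\big\}
\end{equation}
for a slowly varying function $\phi$. If (\ref{ansatz}) is inserted in (\ref{Taylor}), the terms up to order $\sigma^2$ are
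\begin{equation}\label{force}
f+\sigma(g+A\omega\phi)+\sigma^2(W_0+W_1\phi+W_2\phi^2),
\end{equation}
where
$$
W_0=AD^\ell g+f_2+A_1Q+BQ^2,\qquad W_1=AD^\ell(A\omega)+A_1\omega+2B\omega Q,\qquad W_2=B\omega^2 .
$$
All these fields are periodic in law. For such a field we write
$$
\M U=\fint_Y\E U,\qquad U^\circ=U-\M U .
$$
Given a constant $c_0$, the expression (\ref{force}) equals $c+f^\circ+\Pi[\phi]$, where $c=\M f+\sigma\M g+\sigma^2c_0$ and $\Pi[\phi]=\Pi_0+\Pi_1\phi+\Pi_2\phi^2$, with
$$
\Pi_0=\sigma g^\circ+\sigma^2(W_0-c_0),\qquad \Pi_1=\sigma A\omega+\sigma^2W_1,\qquad \Pi_2=\sigma^2W_2 .
$$

We compare these objects with those of a \emph{reference model}, which are marked by a hat. Fix an even function $\wh\rho\in C_0^\infty(\R)$ with integral one. The reference model has coefficient $\wh a$, so that $\wh\omega=1$, and
$$
\wh F_\e(p)=\lambda p^2+\sigma vp,\qquad \wh\eta=\gamma\,\wh\rho*_x\xi .
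$$
Its noise is white in time, but $\wh X$ and $\wh P$ are H\"older continuous. Note that $\wh f=\lambda\wh P^2$ and $\wh A=2\lambda\wh P$ do not involve $v$, which has yet to be chosen.

\begin{thm}\label{stoch}
There are a number $v$, independent of $N$, and deterministic $c_0,\wh c_0\prec\ell$ such that the following hold. For both models,
\begin{gather}
\|P\|_\infty+\|Q\|_\infty\prec1,\qquad \|W_j\|_\infty\prec\ell,\label{s1}\\
L\|\Pi_0\|_{\beta-1}+L\|\Pi_1\|_{\beta-1}\prec\mu^{2/5},\qquad L\|\Pi_2\|_{\beta-1}\prec\mu .\label{s2}
\end{gather}
Furthermore, for $j=0,1,2$,
\begin{gather}
L\|S_{\ell/8}(\Pi_j-\wh\Pi_j)\|_{\beta-1}\prec\ell^{-1/40},\label{s3}\\
\sigma\|X-\wh X\|_\infty+\sigma^2\|Gf^\circ-\wh G\wh f^\circ\|_\infty\prec N^{-1/4},\qquad
\sigma\|\wh X\|_\infty+\sigma^2\|\wh G\wh f^\circ\|_\infty\prec\mu^{1/2}.\label{s4}
\end{gather}
\end{thm}

\section{Stochastic estimates}

This section contains the proof of Theorem \ref{stoch}. Estimates stated without hats apply to the reference model as well. Let $\md_y$ be the Malliavin derivative with respect to $\xi(y)$. We use the Gaussian Poincar\'e and covariance inequalities: for $2\le q<\infty$,
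\begin{equation}\label{Poincare}
\begin{aligned}
\|\mathcal X-\E\mathcal X\|_{L^q(\mathbb P)}^2&\le C_q\int\|\md_y\mathcal X\|^2_{L^q(\mathbb P)}\,dy,\\
|\mathrm{Cov}(\mathcal X,\mathcal Y)|&\le\int\|\md_y\mathcal X\|_{L^2(\mathbb P)}\|\md_y\mathcal Y\|_{L^2(\mathbb P)}\,dy .
\end{aligned}
\end{equation}
Both follow from the Clark--Ocone formula \cite{Nualart}.

The derivative $J(z,y)=\md_yP(z)=\int D(z,z')\rho(z',y)\,dz'$ is deterministic. Let $J_0$ be the kernel of $\gamma\wh DS_1$. Then $|J_0(z)|\le C\br z^{-2}$, and $|J_0(z')-J_0(z)|\le C|z-z'|\br z^{-3}$ if $|z-z'|\le\br z/2$. Hence (\ref{normal}) and (\ref{DR}) with $R=1$ give
\begin{equation}\label{J}
J(z,y)-\omega(z)J_0(z-y)\prec\br{z-y}^{-3}.
\end{equation}
The kernel $\wh J=\gamma\wh D*_x\wh\rho$ satisfies (\ref{J}) with the same $J_0$ and with $\omega=1$. Consequently each of the fields $U=P,f,f_1,f_2,A,A_1,B$ satisfies
\begin{equation}\label{basic}
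U(z)\prec1,\qquad \md_yU(z)\prec\br{z-y}^{-2}.
\end{equation}
Since $\|\br\cdot^{-2}\|_{L^{3/2}}\prec1$, (\ref{Poincare}) and Young's convolution inequality show that, for these fields and any deterministic $\varphi$,
\begin{equation}\label{test}
\int\varphi\,(U-\E U)\prec\|\varphi\|_{L^{6/5}} .
\end{equation}

For $|z-z'|\le N/2$ we have $|D-\partial_x\Gamma|(z,z')\le C(L+|z-z'|)^{-2}$, and the right side has $L^2$ norm $O(L^{-1/2})$. Take a white noise on $\R^2$ that agrees with $\xi$ on the ball of radius $N/4$ about $z$. Then
\begin{equation}\label{couple}
P(z')-P_\infty(z')\prec N^{-1/4}\qquad\text{for }|z'-z|\le N^{1/4}.
\end{equation}
In particular $\M W_2-\lambda\prec N^{-1/4}$.

We write $U\in\cO(K,\alpha)$ if $U(z)\prec K$ and $S_rU(z)\prec Kr^{-\alpha}$ for all scales $r$. The first lemma says that such a bound improves by $1/2$ on passing from a derivative to the field itself.

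\begin{lemma}\label{gain}
Let $0\le\alpha\le1$. Suppose that $U$ is periodic in law, $U\prec K$, and
$$
\md_yU(z)-W(z)J_0(z-y)\prec K\br{z-y}^{-2-\alpha}
$$
for some $W\in\cO(K,\alpha)$. Then $\md_yS_rU(z)\prec Kr^{-\alpha}(r+|z-y|)^{-2}$ and $U^\circ\in\cO(K,\alpha+\frac12)$.
\end{lemma}

\begin{proof}
First, $\int W\varphi\prec Ks^{-\alpha}$ for every deterministic bump $\varphi$ at scale $s$. This is trivial for $s<1$. Otherwise write $1=S_s+\sum_{1\le r<s}(S_r-S_{2r})+(1-S_1)$. In the term with index $r$ we may replace $\varphi$ by $(1-S_{4r})\varphi$, whose $L^1$ norm is at most $Cr/s$. In the last term we may replace it by $(1-S_2)\varphi$. Summation gives the claim.

Now $J_0=\gamma\sum_{1\le s\le N}\wh D_s$. As a function of $z'$, the product $S_r(z-z')\wh D_s(z'-y)$ is $sr^{-1}(r+|z-y|)^{-2}$ times a bump at scale $s$ if $s\le r$. It is $(s+|z-y|)^{-2}$ times a bump at scale $r$ if $s>r$. Hence $WJ_0$ contributes $\prec Kr^{-\alpha}(r+|z-y|)^{-2}$ to $\md_yS_rU(z)$. So does the remainder, because $|S_r|*\br\cdot^{-2-\alpha}\prec(r+|\cdot|)^{-2-\alpha}$. The $L^2(dy)$ norm of this bound is at most $CKr^{-\alpha-1/2}$. As $\E S_rU=\M U$ for $r\ge1$, the second assertion follows from (\ref{Poincare}).
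\end{proof}

\begin{lemma}\label{orders}
We have $\wh P\in\cO(1,\frac12)$ and $W_2-\lambda\in\cO(1,\frac14)$. If $(U,\alpha)$ is one of the pairs
$$
(A\omega,\tfrac12),\qquad(A\omega-\wh A,\tfrac34),\qquad(f^\circ,1),\qquad(f^\circ-\wh f^\circ,\tfrac54),
$$
then $U\in\cO(1,\alpha)$ and $\md_yS_rU(z)\prec r^{\frac12-\alpha}(r+|z-y|)^{-2}$.
\end{lemma}

\begin{proof}
For $\wh P$, $W_2$ and $A\omega$, use (\ref{basic}) and Lemma \ref{gain} with $W=0$, $\alpha=0$, together with $\M W_2-\lambda\prec N^{-1/4}$ and $\E A=0$. Up to errors $\prec\br{z-y}^{-3}$, (\ref{J}) gives
$$
\md_y(A\omega-\wh A)=2(W_2-\lambda)J_0,\qquad \md_yf=A\omega J_0,\qquad \md_y(f-\wh f)=(A\omega-\wh A)J_0 .
$$
Three more applications of Lemma \ref{gain} finish the proof.
\end{proof}

For a scale $R\ge1$, split
$$
Q=Q^R+\omega\psi_R,\qquad Q^R=D^Rf,\qquad \psi_R=\sum_{R\le r\le N}\wh D_rf .
$$
Since $\wh D_r=\wh D_rS_{r/2}$, Lemma \ref{orders} gives $\wh D_rf\prec1$ and $\wh D_r(f-\wh f)\prec r^{-1/4}$. Also $Q^1\prec1$ by (\ref{conv}). With Bernstein's inequality it follows that
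\begin{equation}\label{psi}
Q,\ Q^R,\ \psi_R\prec1,\qquad \psi_R-\wh\psi_R\prec R^{-1/4},\qquad \mathrm{osc}_s\psi_R\prec s/R,
\end{equation}
where $\mathrm{osc}_s\psi=\sup_{|z-z'|\le s}|\psi(z)-\psi(z')|$.

The next lemma moves a slowly varying factor through $D^\ell$. The factor may depend on the noise in any way.

\begin{lemma}\label{comm}
For $1\le s\le N$ there is a random variable $\mathcal K_s\prec1$ such that, for every bounded function $\psi$,
$$
\|D^\ell(A\omega\psi)-\psi D^\ell(A\omega)\|_\infty\le\mathcal K_s\,\ell\,\big(\mathrm{osc}_s\psi+s^{-1/2}\|\psi\|_\infty\big).
$$
\end{lemma}

\begin{proof}
We must bound $\int D^\ell(z,z')(A\omega)(z')(\psi(z')-\psi(z))\,dz'$. Partition $\T_N$ into rectangles $I$ of diameter at most $s$ and measure comparable to $s^3$. On those within distance $s$ of $z$, we have $|\psi(z')-\psi(z)|\le C\,\mathrm{osc}_s\psi$. On each of the others, replace $\psi(z')$ by one of its values there. By (\ref{conv}) these two steps account for the first term. What remains is at most
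$$
2\|\psi\|_\infty\sum_{\mathrm{dist}(z,I)\ge s}|D^\ell(1_IA\omega)(z)| .
$$
By (\ref{DR}), (\ref{test}) and $\E A=0$, each summand is $\prec\ell s^{5/2}\mathrm{dist}(z,I)^{-3}$, simultaneously for all $z$ and $I$. Finally, $\sum s^3\mathrm{dist}(z,I)^{-3}\le C\log N$.
\end{proof}

We now identify the transport coefficient. The response of the scales below $R$ to a constant slope is described by
$$
\cV_R=AD^R(A\omega)+A_1\omega+2B\omega Q^R,\qquad v_R=\M\cV_R .
$$
By (\ref{conv}) and (\ref{basic}),
\begin{equation}\label{VR}
\cV_R\prec R,\qquad |\md_yQ^R(z)|+|\md_y\cV_R(z)|\prec R\br{z-y}^{-2}.
\end{equation}
Since $D^R\E f=D\E f$, we have
\begin{equation}\label{vR}
v_R=\fint_Y\Big\{\omega\,\E A_1+2\omega\,(\E B)\,D\E f+\int D^R(z,z')\,\mathcal C(z,z')\,dz'\Big\}dz,
\end{equation}
where $\mathcal C(z,z')=\omega(z')\,\mathrm{Cov}(A(z),A(z'))+2\omega(z)\,\mathrm{Cov}(B(z),f(z'))$. Let $v_R^\infty$ be the same expression on $\R^2$ without damping. That is, $P$ is replaced by $P_\infty$, $D^R$ by $\partial_x\Gamma-\omega S_R\partial_x\wh\Gamma$, and $D\E f$ by $\partial_x\chi_f$, where $\chi_f$ is a periodic solution of $\partial_t\chi_f-\partial_x(a\partial_x\chi_f)=\E f-\M f$.

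\begin{lemma}\label{drift}
The limit $v=\lim_{R\to\infty}v_R^\infty$ along powers of $2$ exists. With this choice of $v$,
$$
|v_R-v|+|\wh v_R-v|\prec R^{-1/5}\qquad\text{for }1\le R\le N^{1/8}.
$$
\end{lemma}

\begin{proof}
Let $1\le R\le2N^{1/8}$. We first claim that
\begin{equation}\label{parity}
\M\big[\wh A\,\wh D^R\wh A\big]=O(N^{-1}).
\end{equation}
The left side equals $\sum_{n\in\Lambda_N}k(n)$, where $k$ is the convolution of the kernel of $\wh D^R$ with the covariance of $\wh A$, both taken on $\R^2$ before periodization. The function $k$ is odd in $x$, so the terms with $n\in\Z(N,0)$ cancel. The other terms are negligible, because $|k(z)|\le C_jN^C(1+|z|/L)^{-j}$ for every $j$ and $N/L=N^\delta$. This proves (\ref{parity}), and with it $\wh v_R=v+O(N^{-1})$ for any choice of $v$.

Next, as $D^{2R}-D^R=\omega\wh D_R$ and $\M\wh D_Rf=0$,
$$
v_{2R}-v_R=\M\big[S_{R/2}(A\omega)\,\wh D_R(A\omega)+2S_{R/2}(W_2-\lambda)\,\wh D_Rf\big].
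$$
We could insert $S_{R/2}$ because $\M$ is also the average of the expectation over $\T_N$. By Lemma \ref{orders}, the second term is $\prec R^{-1/4}$, and replacing $A\omega$ by $\wh A$ in the first costs $\prec R^{-1/4}$. Thus (\ref{parity}) yields
\begin{equation}\label{Cauchy}
v_{2R}-v_R\prec R^{-1/4}\qquad\text{for }R\le N^{1/8}.
\end{equation}

Finally we show that
\begin{equation}\label{vol}
v_R-v_R^\infty\prec RN^{-1/4}.
\end{equation}
For the first two terms in (\ref{vR}) this follows from (\ref{couple}) and the energy estimate on the cell, applied after the spatial mean of $\E f$ has been subtracted. By (\ref{Poincare}), $\mathcal C(z,z')\prec\br{z-z'}^{-1}$, and its counterpart on $\R^2$ is at most $C\br{z-z'}^{-1}$. By (\ref{DR}) and Theorem \ref{kernel}, the region $|z-z'|>N^{1/4}$ therefore contributes $\prec RN^{-1/4}$ in both settings. In the remaining region the two versions of $\mathcal C$ differ by $\prec N^{-1/4}$, by (\ref{couple}), and the two versions of $D^R$ differ by $O(L^{-2})$. This gives (\ref{vol}).

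Taking $N=R^8$ in (\ref{Cauchy}) and (\ref{vol}), we find $|v^\infty_{2R}-v^\infty_R|\le CR^{-1/5}$. Hence $v$ exists and $|v_R^\infty-v|\le CR^{-1/5}$. A second use of (\ref{vol}) completes the proof.
\end{proof}

\begin{remark}\label{example}
Let $a=1$, $F=(1+\cos2\pi(x+t))p^2$ and $\eta=\rho*\xi$, where $\rho\in C_0^\infty(\R^2)$ is even in $x$ and has integral one. Let $\nu$ be the spectral measure of $P_\infty$, normalized to have mass one. With $d(k,\tau)=k\tau/(\tau^2+k^4)$, the real part of the symbol of $\partial_x(\partial_t-\partial_x^2)^{-1}$, formula (\ref{vR}) gives
$$
v=\E P_\infty^2\Big\{d(2\pi,2\pi)+2\int d(2\pi+k,2\pi+\tau)\,\nu(dk,d\tau)\Big\}.
$$
If $\rho$ is spread out by a parabolic dilation, then $\nu$ concentrates at the origin and its density tends to zero rapidly elsewhere. Since $d$ is locally integrable, the bracket tends to $3d(2\pi,2\pi)>0$. So $v\ne0$ for a sufficiently wide $\rho$.
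\end{remark}

\begin{lemma}\label{cubic}
We have $g^\circ\in\cO(1,\frac12)$ and $g^\circ-\wh g^\circ\in\cO(1,\frac12+\frac1{40})$.
\end{lemma}

\begin{proof}
Clearly $g\prec1$. Fix a scale $s\ge1$, let $R$ be the largest scale not exceeding $s^{1/8}$, and write
$$
g=g^R+\sum_{R\le r\le N}A\omega\,\wh D_rf,\qquad g^R=f_1+AQ^R .
$$
By the supports of the Fourier transforms, $S_s(A\omega\wh D_rf)=S_sU_r$, where
$$
U_r=S_{\min(r,s)/4}(A\omega)\,\wh D_rf .
$$
If $r\ge s$, Lemma \ref{orders} gives $U_r\prec s^{-1/2}$ and $U_r-\wh U_r\prec s^{-3/4}$. If $r<s$, it gives $U_r\prec1$ and $\md_yU_r(z)\prec\br{z-y}^{-2}$, with an additional factor $r^{-1/4}$ in both bounds for $U_r-\wh U_r$. In this case we apply Lemma \ref{gain} with $W=0$ and $\alpha=0$. In either case,
\begin{equation}\label{Ur}
S_sU_r^\circ\prec s^{-1/2},\qquad S_s(U_r-\wh U_r)^\circ\prec R^{-1/4}s^{-1/2}.
\end{equation}

For the remaining term, $\md_yg^R=(A_1+2BQ^R)J+AD^R(AJ(\cdot,y))$. By (\ref{J}) and (\ref{conv}),
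$$
\md_yg^R(z)-\cV_R(z)J_0(z-y)-A(z)\int\varphi A\prec R\br{z-y}^{-3},
$$
where $\varphi(z')=D^R(z,z')\,\omega(z')\big(J_0(z'-y)-J_0(z-y)\big)$. Put $n=\br{z-y}$. Then
$$
\varphi(z')\prec
\begin{cases}
R\,n^{-3}|z-z'|^{-2}&\text{if }|z-z'|\le n/2,\\
R\,|z-z'|^{-3}\big(\br{z'-y}^{-2}+n^{-2}\big)&\text{if }|z-z'|>n/2.
\end{cases}
$$
So $\|\varphi\|_{L^{6/5}}\prec Rn^{-5/2}$, and (\ref{test}) shows that
$$
\md_y(g^R-v_R\wh P)(z)-\cV_R^\circ(z)J_0(z-y)\prec R\br{z-y}^{-5/2}.
$$
By (\ref{VR}) and Lemma \ref{gain}, $\cV_R^\circ\in\cO(R,\frac12)$. Using that lemma again, now with $\alpha=\frac12$, and then Lemma \ref{drift}, we obtain
$$
S_s\big((g^R)^\circ-v\wh P\big)\prec Rs^{-1}+R^{-1/5}s^{-1/2}\le Cs^{-\frac12-\frac1{40}} .
$$
The same bound holds for $\wh g^R$. Together with (\ref{Ur}) and $\wh P\in\cO(1,\frac12)$, this proves the lemma.
\end{proof}

\begin{lemma}\label{quartic}
Let $R=\ell^8$. There is a deterministic $c_0\prec\ell$ such that each of the fields
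$$
W_2-\lambda,\qquad W_1-v-2\lambda\wh\psi_\ell,\qquad
W_0-c_0-v\wh\psi_R-\lambda\wh\psi_R(2\wh\psi_\ell-\wh\psi_R)
$$
has norm $\|\cdot\|_{-1/4}\prec\ell^{-1/5}$.
\end{lemma}

\begin{proof}
Suppose that $U^\circ\in\cO(K,\frac12)$, and that $\psi\prec1$ has frequencies of size at most $4/s$ for a scale $s\ge1$. For $r\ge1$ we may replace $U^\circ$ by $S_{\min(r,s)/8}U^\circ$ in $S_r(U^\circ\psi)$. Hence
\begin{equation}\label{average}
\|U^\circ\|_{-1/4}\prec KL^{-1/4},\qquad \|U^\circ\psi\|_{-1/4}\prec K(L^{-1/4}+s^{-1/2}).
\end{equation}
From $Q^R=Q^\ell+\omega(\psi_\ell-\psi_R)$ and $g=g^R+A\omega\psi_R$ we obtain the identities
\begin{align*}
W_1&=\cV_\ell+2W_2\psi_\ell,\\
W_0&=U+\cV_\ell\psi_R+W_2\psi_R(2\psi_\ell-\psi_R)+A\big\{D^\ell(A\omega\psi_R)-\psi_RD^\ell(A\omega)\big\},
\end{align*}
where $U=AD^\ell g^R+f_2+A_1Q^R+B(Q^R)^2\prec\ell$. Set $c_0=\M U$. By Lemma \ref{comm} with $s=R^{1/2}$ and (\ref{psi}), the last term of $W_0$ is $\prec\ell R^{-1/4}=\ell^{-1}$. By (\ref{conv}), (\ref{VR}) and Lemma \ref{gain},
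$$
U^\circ\in\cO(\ell R,\tfrac12),\qquad \cV_\ell^\circ\in\cO(\ell,\tfrac12),\qquad W_2^\circ\in\cO(1,\tfrac12).
$$
Since $L^{-1/4}\le\ell^{-12}$, (\ref{average}) allows us to replace $U$, $\cV_\ell$, $W_2$ by their means with an error $\prec\ell^{-1/2}$. We then replace $v_\ell,\M W_2,\psi_\ell,\psi_R$ by $v,\lambda,\wh\psi_\ell,\wh\psi_R$. By Lemma \ref{drift}, (\ref{couple}) and (\ref{psi}), this costs $\prec\ell^{-1/5}$ in the uniform norm.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{stoch}]
The bounds (\ref{s1}) follow from (\ref{basic}), (\ref{psi}) and (\ref{conv}). If $U\in\cO(1,\frac12+\alpha)$ with $\alpha\ge0$, then
$$
\sigma L\|U\|_{\beta-1}\prec\sigma L^\beta\le\mu^{2/5},\qquad
\sigma L\|S_{\ell/8}U\|_{\beta-1}\prec\mu^{2/5}\ell^{-\alpha}.
$$
By Lemmas \ref{orders} and \ref{cubic}, this controls the terms of order $\sigma$ in (\ref{s2}) and (\ref{s3}). For the terms of order $\sigma^2$, apply Lemma \ref{quartic} to both models and note that $\sigma^2L=\mu$ and $\beta-1<-1/4$.

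It remains to prove (\ref{s4}). By (\ref{normal}) and (\ref{DR}), $X(z)-\wh X(z)$ is a Wiener integral with kernel $\prec\br{z-y}^{-2}$, so $X-\wh X\prec1$. Also $\wh X\prec\|\wh G\|_{L^2}\le CL^{1/2}$. By (\ref{DR}) and (\ref{test}), $(G-\wh G)(f-\E f)\prec N^{1/2}$. The function $\E f-\M f$ is periodic with mean zero, so its images under $G$ and $\wh G$ are $\prec1$. (For the spatial mean, solve an ordinary differential equation in $t$; for the rest, use the energy estimate on the cell and local boundedness.) Finally, Lemma \ref{orders} and (\ref{Young}) give $\wh G(f^\circ-\wh f^\circ)\prec L^{3/4}$ and $\wh G\wh f^\circ\prec L$. Since $\sigma^2=N^{-1}$, (\ref{s4}) follows.
\end{proof}

\section{Approximate solutions of the damped equations}

Define
$$
\cN(\Theta)=\partial_t\Theta-\partial_x(a\partial_x\Theta)-\sigma^2\big\{F_\e(z,\sigma^{-1}\partial_x\Theta)-c\big\}-\sigma\eta,
$$
and let $\wh\cN$ be the corresponding operator for the reference model. If $u$ is the solution in Theorem \ref{general}, then $\cN(\sigma u-\e ct)=0$.

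\begin{thm}\label{approx}
With probability tending to one, the following is true. For every bounded measurable $w$ on $\T_N$ such that
\begin{equation}\label{osc}
|w(x,t)-w(x',t)|\le\mu^{1/4}\qquad\text{whenever }|x-x'|\le L,
\end{equation}
there are continuous functions $\Theta$, $\wh\Theta$ on $\T_N$, with bounded $x$-derivatives, for which
\begin{gather}
\|\cN(\Theta)+L^{-2}(\Theta-w)\|_\infty+\|\wh\cN(\wh\Theta)+L^{-2}(\wh\Theta-w)\|_\infty\le\mu^3N^{-2},\label{a1}\\
\|\Theta-\wh\Theta\|_\infty\le\mu^3,\qquad \|\wh\Theta-L^{-2}\wh Gw\|_\infty\le\mu^{1/5}.\label{a2}
\end{gather}
\end{thm}

\begin{proof}
We work on the event where the bounds of Theorem \ref{stoch} hold with $\prec$ replaced by $\le\mu^{-1/100}$. We require the same, for both models, of the bounds $\mathcal K_{L^{1/2}}\prec1$ and $(1+\|P\|_\infty)^C\prec1$, with $C$ large. By Markov's inequality the probability of this event tends to one. The rest of the argument is deterministic.

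If a function $w_0(t)$ is added to $w$, we may add $L^{-2}\wh Gw_0$ to both $\Theta$ and $\wh\Theta$. So we assume that $w$ has spatial mean zero, and then $\|w\|_\infty\le\mu^{-1}$. Let $w_1$ be a mollification of $w$ in $x$ at length $L$. By (\ref{osc}), $\|w-w_1\|_\infty+L\|\partial_xw_1\|_\infty\le C\mu^{1/4}$. As $\wh Dw=\wh D(w-w_1)+\wh G\partial_xw_1$, we get $\|\wh Dw\|_\beta\le CL\mu^{1/4}$.

Consider the equation
\begin{equation}\label{fixed}
\phi=\wh DS_\ell\big(\Pi[\phi]+NL^{-2}w\big)
\end{equation}
in the ball $\|\phi\|_\beta\le\mu^{-4/5}$. For $\phi,\phi'$ in this ball, (\ref{s2}) and (\ref{Young}) give
\begin{equation}\label{contract}
L\|\Pi[\phi]\|_{\beta-1}\le\mu^{-2/3},\qquad
L\|\Pi[\phi]-\Pi[\phi']\|_{\beta-1}\le\mu^{1/6}\|\phi-\phi'\|_\beta .
\end{equation}
The contribution of $w$ to (\ref{fixed}) has norm at most $C\mu^{-3/4}$. Thus the right side is a contraction of the ball, and (\ref{fixed}) has a solution $\phi$. Let $\wh\phi$ be the solution for the reference model. Its frequencies have size at most $2/\ell$, so
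$$
S_\ell\big(\Pi[\phi]-\wh\Pi[\wh\phi]\big)=S_\ell\big(\Pi[\phi]-\Pi[\wh\phi]\big)
+\sum_{j=0}^2S_\ell\big(\wh\phi^{\,j}\,S_{\ell/8}(\Pi_j-\wh\Pi_j)\big).
$$
Applying $\wh D$ to the left side gives $\phi-\wh\phi$. Hence the first term on the right can be absorbed by (\ref{contract}), and (\ref{s3}) yields
\begin{equation}\label{diff}
L\big\|S_\ell\big(\Pi[\phi]-\wh\Pi[\wh\phi]\big)\big\|_{\beta-1}\le\mu^{-2}\ell^{-1/40}\le\mu^4 .
\end{equation}

We now set
$$
\Theta=\sigma X+\sigma^2G\big(f^\circ+\Pi[\phi]\big)+L^{-2}Gw
$$
and define $\wh\Theta$ in the same way. By (\ref{fixed}), $\sigma^{-1}\partial_x\Theta=P+\sigma q$ with
$$
q=Q+\omega\phi+D^\ell\big(\Pi[\phi]+NL^{-2}w\big)=Q+\omega\phi+\sigma D^\ell(g+A\omega\phi)+O(\sigma^2\ell^3).
$$
Here we used (\ref{conv}) and (\ref{s1}), and absorbed powers of $\mu^{-1}$ into one factor $\ell$. By Lemma \ref{comm} with $s=L^{1/2}$, the function $q$ differs from (\ref{ansatz}) by $O(\sigma\ell^2L^{-1/4})$. Therefore (\ref{Taylor}) gives
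$$
F_\e(z,P+\sigma q)-c=f^\circ+\Pi[\phi]+O(\sigma^2\ell^3L^{-1/4}).
$$
By the definition of $G$, it follows that $\cN(\Theta)+L^{-2}(\Theta-w)=O(N^{-2}\ell^3L^{-1/4})$. The same computation applies to $\wh\Theta$, and (\ref{a1}) is proved.

For (\ref{a2}), write
\begin{align*}
\Theta-\wh\Theta={}&\sigma(X-\wh X)+\sigma^2(Gf^\circ-\wh G\wh f^\circ)+(G-\wh G)\big(\sigma^2\Pi[\phi]+L^{-2}w\big)\\
&+\sigma^2\wh G(1-S_\ell)\big(\Pi[\phi]-\wh\Pi[\wh\phi]\big)+\sigma^2\wh GS_\ell\big(\Pi[\phi]-\wh\Pi[\wh\phi]\big).
\end{align*}
By (\ref{s1}), $\Pi[\phi]$ and $\wh\Pi[\wh\phi]$ are bounded by $N^{-1/3}$. On $L^\infty$, the operator $G-\wh G$ has norm $\prec N$ by (\ref{DR}), and $\wh G(1-S_\ell)$ has norm at most $C\ell^2$. With (\ref{s4}), this shows that the first four terms are $O(N^{-1/5})$. The last is $O(\mu^5)$ by (\ref{Young}) and (\ref{diff}). This is the first bound in (\ref{a2}). The second follows from (\ref{s4}) and $\sigma^2\|\wh G\wh\Pi[\wh\phi]\|_\infty\le C\mu^{1/3}$, a consequence of (\ref{contract}).
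\end{proof}

\section{Proof of Theorem \ref{main1}}

We prove the more general Theorem \ref{general}. Let $h$ be the solution of (\ref{KPZ}) driven by the white noise $\dot W(x,t)=\e^{-3/2}\xi(x/\e,t/\e^2)$. Let $h^\e$ be defined in the same way, with $\dot W$ replaced by $\wh\rho_\e*_x\dot W$, where $\wh\rho_\e=\e^{-1}\wh\rho(\cdot/\e)$.

\begin{lemma}\label{CH}
The parabolic $C^{1/3}$ norm of $h$ on $(\R/\Z)\times[0,T]$ is almost surely finite, and $\sup|h^\e-h|\le\e^{1/8}$ on this set with probability tending to one.
\end{lemma}

\begin{proof}
This is standard, and we recall the argument for $\lambda\neq0$; the linear case is simpler. Let $Z$ and $Z^\e$ be the corresponding solutions of (\ref{SHE}), and let $k_t$ be the heat kernel of $\wh a\partial_x^2+v\partial_x$ on the circle. Convolution with $\wh\rho_\e$ is uniformly bounded on $L^2$. So the mild formulation and the Burkholder inequality bound all moments of the $C^{1/3}$ norms of $Z$ and $Z^\e$, uniformly in $\e$ (see \cite{Walsh}). Moreover, for $\varphi=k_{t-s}(x-\cdot)Z(\cdot,s)$,
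$$
\|\wh\rho_\e*\varphi-\varphi\|_{L^2}^2\le C\e^{1/2}(t-s)^{-3/4}\|Z\|_{C^{1/3}}^2 .
$$
The Burkholder and Gronwall inequalities then give $\|Z^\e(z)-Z(z)\|_{L^q(\mathbb P)}\le C_q\e^{1/4}$, and hence $\sup|Z^\e-Z|\prec\e^{1/4}$. The law of $Z$ does not depend on $\e$, and $Z$ is almost surely strictly positive \cite{Mueller,GP2}. We conclude by taking logarithms.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{general}]
Let $c_*=\lambda\gamma^2\|\wh\rho\|_{L^2}^2/(2\wh a)$. By It\^o's formula,
$$
w(x,t)=h^\e(\e x,\e^2t)+\e(c_*-\wh c)\,t
$$
solves $\wh\cN(w)=0$ for $0\le t\le TN^2$, and $\partial_xw$ is bounded there. Extend $w$ to $\T_N$ by setting $w=h_0(\e x)$ at the other times in $[-N^2,(T_0-1)N^2)$. By Lemma \ref{CH}, with probability tending to one, $w$ satisfies (\ref{osc}) and $\|w\|_\infty\le N^C$. Let $\Theta,\wh\Theta$ be given by Theorem \ref{approx}.

Since $w=h_0(\e x)$ for $-N^2\le t\le0$, we have
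$$
|L^{-2}\wh Gw(x,0)-h_0(\e x)|\le C\mu+N^Ce^{-\mu^{-2}} .
$$
Thus $|\wh\Theta-w|\le2\mu^{1/5}$ at $t=0$, by (\ref{a2}). In the equation for $\wh\Theta-w$ the noise cancels, and (\ref{a1}) becomes
$$
\big|(\partial_t-\wh a\partial_x^2-b_1\partial_x+L^{-2})(\wh\Theta-w)\big|\le\mu^3N^{-2}
$$
with a bounded function $b_1$. The maximum principle and (\ref{a2}) give
\begin{equation}\label{close}
|\Theta-w|\le2\mu^{1/5}e^{-t/L^2}+2\mu^3\qquad\text{for }0\le t\le TN^2 .
\end{equation}

We can now treat the damping term in the equation for $\Theta$ as an error. Let $e=\Theta-(\sigma u-\e ct)$. As $F_\e$ is locally Lipschitz in $p$, there is a bounded function $b_2$ such that
$$
\big|\partial_te-\partial_x(a\partial_xe)-b_2\partial_xe\big|\le\mu^3N^{-2}+L^{-2}|\Theta-w| .
$$
At $t=0$ we have $e=\Theta-w$. By (\ref{close}) and the maximum principle, whose constant does not depend on the size of $b_2$,
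$$
|e|\le C\mu^{1/5}+CTN^2L^{-2}\mu^3\le C\mu^{1/5}.
$$
Hence $|\sigma u-\e ct-w|\le C\mu^{1/5}$. With
$$
C_\e=\e^{-1}(c+c_*-\wh c),
$$
this reads $|h_\e-h^\e|\le C\e^{\delta/5}$. Lemma \ref{CH} now gives (\ref{rate}) for every $\theta<\delta/5$.

Finally, (\ref{couple}) shows that $c\to\fint_Y\E F_0(z,P_\infty)\,dz$, and likewise
$$
\wh c\to\lambda\gamma^2\int_0^\infty\big\|\partial_xe^{t\wh a\partial_x^2}\wh\rho\big\|_{L^2(\R)}^2dt=c_* .
$$
This identifies the limit of $\e C_\e$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

Let $\mathcal M=\partial_t-a\partial_x^2-b\partial_x$, with $b$ as in (\ref{density}). By the maximum principle, the Fredholm alternative and the Krein--Rutman theorem, the kernel of $\mathcal M$ on periodic functions consists of the constants, and the kernel of its adjoint is spanned by a positive function, namely $m$. So $(\varphi,e)\mapsto\mathcal M\varphi+e$ is an isomorphism between periodic parabolic H\"older spaces, where $\varphi$ has mean zero and $e\in\R$. By the implicit function theorem, $\Phi_p$ and $\overline H(p)$ extend smoothly to nearby slopes. Put $\Psi=\partial_p\Phi_p$. Differentiation in $p$ gives
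$$
\mathcal M\Psi=0,\qquad \mathcal M\,\partial_p^2\Phi_p=\partial_p^2H(z,\partial_x\Phi_p)(\partial_x\Psi)^2 .
$$
The functions $\Psi-x-\overline H{}'(p)t$ and $\partial_p^2\Phi_p-\overline H{}''(p)t$ are periodic. Averaging against $m$, we find
\begin{equation}\label{Hbar}
V:=\overline H{}'(p)=\fint_Ybm,\qquad
\overline H{}''(p)=\fint_Ym\,\partial_p^2H(z,\partial_x\Phi_p)(\partial_x\Psi)^2 .
\end{equation}

By (\ref{density}) there is a function $\Xi$ with
$$
\partial_x\Xi=m,\qquad \partial_t\Xi=bm-\partial_x(am),
$$
and $\Xi-x-Vt$ is periodic. The map $(x,t)\mapsto(\Xi,t)$ is a diffeomorphism with Jacobian $m$. It turns $\Z^2$-periodic functions into $\Lambda$-periodic ones, with $\Lambda$ as in Section 2. For a function $U(\Xi,t)$ the chain rule gives
$$
\mathcal M\big[U(\Xi(x,t),t)\big]=\partial_tU-\partial_\Xi\big(am^2\partial_\Xi U\big).
$$
If we write $u=\Phi_p+\sigma U(\Xi,t)$, then (\ref{HJ}) becomes
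$$
\partial_tU=\partial_\Xi(am^2\partial_\Xi U)+\sigma F_\e(z,\partial_\Xi U)+\eta,
$$
where
$$
F_\e(z,q)=\sigma^{-2}\big\{H(z,\partial_x\Phi_p+\sigma mq)-H(z,\partial_x\Phi_p)-\sigma bmq\big\}.
$$
Condition (\ref{Fe}) holds with
$$
F_j(z,q)=\frac{(mq)^{j+2}}{(j+2)!}\,\partial_p^{j+2}H(z,\partial_x\Phi_p),\qquad j=0,1,2 .
$$
This follows from Taylor's formula if $|\sigma q|\le1$, and from the growth condition on $H$ otherwise. In the new variables $m^{1/2}\xi(dy)$ is a white noise, and with respect to it $\eta$ has the kernel $\rho(z,y)m(y)^{-1/2}$. So we are in the setting of Theorem \ref{general}.

Since $\mathcal M\Psi=0$ and $\Psi-\Xi$ is periodic, the function $\omega$ for the transformed equation is $\partial_\Xi\Psi=m^{-1}\partial_x\Psi$. Cell averages and integrals in the new variables carry the weight $m$ in the old ones. Therefore (\ref{coeff}) gives the values of $\wh a$ and $\gamma$ in (\ref{coeff2}), and by (\ref{Hbar}),
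$$
\lambda=\frac12\fint_Y\Big(\frac{\partial_x\Psi}{m}\Big)^2m^2\,\partial_p^2H(z,\partial_x\Phi_p)\,m=\frac12\overline H{}''(p).
$$

The initial value $\sigma U(\Xi,0)$ differs from $h_0(\e\Xi)$ by $O(\e)$. By the comparison principle, this changes $\sigma U$ by $O(\e)$ at all later times. At the point $(x/\e-Vt/\e^2,t/\e^2)$ we have $\e\Xi=x+O(\e)$, and $h$ is H\"older continuous by Lemma \ref{CH}. Theorem \ref{general} therefore yields (\ref{rate}), again for every $\theta<\delta/5$. \qed

\end{document}
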